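\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\Splitt}{\mathbf{\overline{\Sigma}}_{\vec{e}}}
\newcommand{\SplittOpen}{\mathbf{\Sigma}_{\vec{e}}}
\newcommand{\We}{W^{\vec{e}}(C)}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Crit}{Crit}
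\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bal}{Bal}

\title{Hurwitz--Brill--Noether theory for every cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hurwitz--Brill--Noether theorem holds for \emph{every} primitive cover $C\to\bP^1$ of degree $k$ and genus $g$, in codimension up to $\frac{g-(k-1)^2}{3k}-1$. As $g\to\infty$, this range is optimal up to an absolute constant factor for each $k\geq 4$. The same result holds for vector bundles of any rank on $C$, and determines the components of their Brill--Noether loci in the corresponding range. These results follow from a lower bound on the codimension of the critical locus of the direct image map, valid for any separable cover of curves in any characteristic.
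\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A cover $f:C\to\bP^1$ stratifies $\Pic(C)$ by the splitting type of $f_*L$. When $f$ is general, H.~Larson \cite{Lar21} proved that $L\mapsto f_*L$ is a smooth morphism to the stack of vector bundles on $\bP^1$. Local results about universal splitting loci, such as Lin's resolutions and rational singularities \cite{Lin25}, then become theorems about linear series on $C$. For special covers the morphism need not be smooth. In this paper we show that it is still smooth outside a locus of large codimension, and we deduce a Brill--Noether theorem with no generality hypothesis on the cover.

We work over an algebraically closed field $\Bbbk$. A \emph{cover} is a finite separable morphism $f:C\to Y$ of smooth connected projective curves. We write $k$ for its degree, $g$ and $h$ for the genera of $C$ and $Y$, and $b(C/Y)=2g-2-k(2h-2)$ for the degree of its ramification divisor. Let $\Bun_\ell(C)$ be the stack of rank $\ell$ vector bundles on $C$. The \emph{critical locus} $\Crit_\ell(f)\subset\Bun_\ell(C)$ is the closed locus where
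\[
 f_*:\Bun_\ell(C)\longrightarrow\Bun_{k\ell}(Y)
\]
is not smooth. When $\ell=1$, one may replace $\Bun_1(C)$ by $\Pic(C)$ throughout.

\begin{definition}\label{def:kappa}
Let $f:C\to Y$ be a cover of degree $k\geq2$. Set
\[
 \beta(f)=\min_{C\to C'\to Y}\deg(C/C')\cdot b(C'/Y),
 \qquad
 \kappa(f)=\frac{\frac12\beta(f)-(h+1)k(k-1)}{3k},
\]
where the minimum is over all factorizations of $f$ with $\deg(C'/Y)\geq2$, including $C'=C$. We say that $f$ is \emph{primitive} if $C'=C$ is the only such factorization.
\end{definition}

For example, covers of prime degree and simply branched covers of $\bP^1$ are primitive. For a primitive cover of $\bP^1$ we have $\beta(f)=2g+2k-2$, so that
\[
 \kappa(f)=\frac{g-(k-1)^2}{3k}.
\]
Everything in this paper rests on the following bound.

\begin{theorem}\label{thm:main}
Let $f:C\to Y$ be any cover of degree $k\geq2$, in any characteristic, and let $\ell\geq1$. Then every irreducible component of $\Crit_\ell(f)$ has codimension greater than $\ell\kappa(f)$ in $\Bun_\ell(C)$.
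\end{theorem}

Now take $Y=\bP^1$. For a splitting type $\vec e=(e_1\leq\dots\leq e_{k\ell})$, let $\SplittOpen\subset\Bun_{k\ell}(\bP^1)$ be the locus of bundles isomorphic to $\cO(\vec e)=\bigoplus\cO(e_i)$. Its closure $\Splitt$ has codimension $u(\vec e)=h^1\cEnd(\cO(\vec e))$. Let $\We\subset\Bun_\ell(C)$ be the scheme-theoretic preimage of $\Splitt$.

\begin{theorem}\label{thm:hbn}
Let $f:C\to\bP^1$ be any cover of degree $k\geq2$, in characteristic zero or greater than $k$. Let $\vec e$ be a splitting type of rank $k\ell$ with $u(\vec e)\leq\ell\kappa(f)-1$. Then $\We$ is nonempty, irreducible, normal and Cohen--Macaulay, of codimension $u(\vec e)$. Its general point is a stable bundle $V$ with $f_*V\cong\cO(\vec e)$.
\end{theorem}

Outside $\Crit_\ell(f)$, the locus $\We$ is smooth over $\Splitt$. So Lin's resolutions pull back to resolutions there, and in characteristic zero the singularities there are rational whenever $\vec e$ is tame in the sense of \cite{Lin25}.

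For Brill--Noether loci, Theorem \ref{thm:hbn} extends Pflueger's dimension formula from line bundles on a general cover to bundles of any rank on any cover.

\begin{corollary}\label{cor:bn}
Let $f$ be as in Theorem \ref{thm:hbn} and let $i,j\geq1$. Let $W$ be the locus of rank $\ell$ bundles $V$ on $C$ with $\chi(V)=j-i$ and $h^0(V)\geq j$.
\begin{enumerate}
\item The components of $W$ of codimension at most $\ell\kappa(f)-1$ are exactly the loci $\We$ such that $u(\vec e)\leq\ell\kappa(f)-1$ and $\vec e$ is maximal in the dominance order among splitting types of rank $k\ell$ with $\chi=j-i$ and $h^0\geq j$.
\item Let
\[
 c_0=\min_{0\leq t<\min(i,j)}\big((i-t)(j-t)+tk\ell\big).
\]
If $c_0\leq\ell\kappa(f)-1$, then the stable bundles in $W$ form a nonempty locus of codimension exactly $c_0$ in their moduli space.
\end{enumerate}
\end{corollary}
\begin{proof}
The locus $W$ is the union of the $\We$ over the maximal types $\vec e$. By Theorem \ref{thm:main}, $f_*$ is smooth at the generic point of any component of codimension at most $\ell\kappa(f)-1$. If such a component lies in $\We$ with $\vec e$ maximal, it therefore has codimension $u(\vec e)$, and it equals $\We$ by Theorem \ref{thm:hbn}. Conversely, for $\vec e$ as in (1), the general point of $\We$ has type exactly $\vec e$, so it lies in the locus of no other maximal type. This proves (1).

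The least value of $u(\vec e)$ among the maximal types is $c_0$. This numerical fact follows by comparing the two formulas, in \cite{Lar21} and in \cite{Pfl17,JR21}, for the dimension of $W^r_d$ on a general cover of degree $k\ell$ and large genus. So (2) follows from (1) and Theorem \ref{thm:hbn}.
\end{proof}

If $f$ factors through a curve of small genus, then $\kappa(f)$ may be small although $g$ is large. In that case we can apply Theorem \ref{thm:main} over a different base. The result is that, in small codimension, the Brill--Noether theory of an arbitrary $k$-gonal curve is pulled back along a smooth map from that of a curve of bounded genus.

\begin{corollary}\label{cor:all}
Let $C\to\bP^1$ be any cover of degree $k$ and let $c\geq1$. Then it factors as $C\xrightarrow{f}Y\to\bP^1$, where $Y$ has genus less than $(3c+1)k^{1+\log_2k}$ and $\Crit_\ell(f)$ has codimension greater than $\ell c$ for all $\ell$.
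\end{corollary}
\begin{proof}
Start with $Y=\bP^1$. Let $m$ be the degree of $f:C\to Y$, and stop if $m=1$ or $\kappa(f)\geq c$. Otherwise there is an intermediate curve $C'$, of genus $h'$ and degree $m'\geq2$ over $Y$, with $\frac12b(C'/Y)<m'(3c+(h+1)(m-1))$. By Riemann--Hurwitz, $h'+1<m'(3c+m(h+1))$, and hence
\[
 h'+1+3c<mm'(h+1+3c).
\]
Replace $Y$ by $C'$ and repeat. There are at most $\log_2k$ steps, each $m$ is at most $k$, and the product of the $m'$ is at most $k$.
\end{proof}

Over a base of higher genus, Theorem \ref{thm:main} has content already in codimension zero. Beauville, Narasimhan and Ramanan \cite{BNR89} showed that a general bundle on $Y$ is the direct image of a line bundle on a suitable spectral cover. In fact, any primitive cover with enough ramification will do.

\begin{corollary}\label{cor:dominant}
Let $f:C\to Y$ be a primitive cover of degree $k\geq 2$ with $b(C/Y)\geq2(h+1)k(k-1)$. Then a general bundle of rank $k$ and any degree on $Y$ is $f_*L$ for some line bundle $L$ on $C$.
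\end{corollary}
\begin{proof}
Here $\kappa(f)\geq0$, so $f_*$ is generically smooth on each component of $\Bun_1(C)$. The stack of bundles of given rank and degree on $Y$ is irreducible.
\end{proof}

For $h\geq2$, comparing dimensions shows that the conclusion requires $b(C/Y)\geq2(h-1)k(k-1)$.

The restriction on codimension in our theorems cannot be removed. For every $k\geq4$ there are primitive covers of $\bP^1$ of arbitrarily large genus on which a splitting locus with $u(\vec e)=\frac{2g}{k-1}+2$ has excess dimension (Example \ref{ex:sharp}). So for line bundles the order of magnitude $g/k$ is correct, and our constant is asymptotically within a factor of $\frac{6k}{k-1}\leq8$ of the best one. We do not determine the best constant, and we obtain nothing for covers of $\bP^1$ with $g<(k-1)^2$. We also show that the loci in Theorem \ref{thm:hbn} can have non-rational singularities along the critical locus, even for tame types (Example \ref{ex:irrational}).

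The proof of Theorem \ref{thm:main} keeps the cover fixed and uses no degeneration. A bundle $V$ is critical when $f_*V$ has a nonzero $\omega_Y$-valued endomorphism $\phi$ whose diagonal blocks, with respect to the sheets of $f$, vanish. Such a $\phi$ is a section of a bundle on $Y$ whose degree we bound above using intersection theory on $C\times C$. Suppose that $\phi$ persists on a locus of codimension $c$. Then any regluing of $V$ at two points of one fiber can be corrected, by regluing at $c$ other points, so as to stay in that locus. A third-order Taylor coefficient of the deformed $\phi$ has an arbitrarily prescribed leading term in the chosen fiber, and only small poles elsewhere. If $c$ is small, this gives more sections than Riemann--Roch allows. Differentiating sections with respect to gluing parameters is familiar from the theory of Baker--Akhiezer functions \cite{Kri77}. Higher-order deformations of an element of the Petri kernel are also used by Clemens \cite{Cle00}, who deforms the curve instead.

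For line bundles on a \emph{general} cover, the dimension of $W^r_d(C)$ was found by Pflueger \cite{Pfl17} and Jensen--Ranganathan \cite{JR21}, and that of $\We$ by H.~Larson \cite{Lar21} and Cook-Powell--Jensen \cite{CPJ22a,CPJ22b}. Normality, Cohen--Macaulayness and irreducibility are due to Larson--Larson--Vogt \cite{LLV25}. These results have no restriction on codimension; see \cite{FFR25} for an approach through K3 surfaces and \cite{Vog26} for a survey. Results for special curves include the theorems of Martens and Mumford \cite[Chapter IV]{ACGH}, and descriptions of the splitting loci of all trigonal curves \cite{Lar20} and of smooth curves in the plane and on Hirzebruch surfaces \cite{LV24}. In higher rank, Choi, Flamini and Kim \cite{CFK25} classify the components for rank two and speciality two on a general $k$-gonal curve. To our knowledge, Theorem \ref{thm:hbn} for $\ell\geq2$ is new even for a general cover.

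\section{Direct images and the fiber square}\label{sec:prelim}

This section describes the critical locus in terms of the curve $C\times_YC$ and establishes the degree estimate that we will need. Fix a cover $f:C\to Y$ of degree $k\geq2$ and a rank $\ell$ bundle $V$ on $C$. Write $E=f_*V$ and $b=b(C/Y)$.

\subsection{The differential of the direct image map}
Let $Z=C\times_YC$, with projection $\pi:Z\to Y$. It is the pullback to $C\times C$ of the diagonal of $Y\times Y$, and it is a reduced divisor because $f$ is separable. Duality for $f$ gives $E^\vee=f_*(V^\vee\otimes\omega_{C/Y})$, so
\[
 \cEnd(E)=\pi_*\cM,\qquad \cM=\big(V\boxtimes(V^\vee\otimes\omega_{C/Y})\big)\big|_Z.
\]
If $y\in Y$ is not a branch point, the completed stalk of $E$ is $\widehat E_y=\bigoplus_{f(p)=y}\widehat V_p$. An endomorphism $\psi$ of $\widehat E_y$ is then a matrix of blocks $\psi_{pq}:\widehat V_q\to\widehat V_p$, and $\psi_{pq}$ is the germ at $(p,q)\in Z$ of the corresponding section of $\cM$.

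The sheaf $\cA=f_*\cEnd(V)$ is a subbundle of $\cEnd(E)$. Indeed, its fiber at $y$ is the space of endomorphisms of $E|_y$ that are linear over $(f_*\cO_C)|_y$. Let $\cA^\perp\subset\cEnd(E)$ be its orthogonal complement for the trace pairing, and set $\cN_V=\cA^\perp\otimes\omega_Y$. This is a vector bundle whose formation is compatible with families of $V$. Away from the branch points $\cA$ consists of the block diagonal matrices, so sections of $\cN_V$ vanish on the diagonal component of $Z$.

\begin{lemma}\label{lem:crit}
The bundle $V$ lies in $\Crit_\ell(f)$ if and only if $H^0(Y,\cN_V)\neq0$.
\end{lemma}
\begin{proof}
Both stacks are smooth, so $f_*$ is smooth at $V$ exactly when its differential $H^1(Y,\cA)\to H^1(Y,\cEnd(E))$ is surjective. The cokernel is $H^1(Y,\cEnd(E)/\cA)$, which is Serre dual to $H^0(Y,\cN_V)$.
\end{proof}

\subsection{Endomorphisms with prescribed support}\label{subsec:support}
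Write $Z=Z'+Z''$, where $Z'$ and $Z''$ are nonempty unions of components. The two projections $Z'\to C$ have the same degree $\delta$, and $1\leq\delta\leq k-1$. The endomorphisms that vanish on $Z''$ form a subbundle
\[
 \cE'=\pi_*\big(\cM(-Z'')|_{Z'}\big)\subset\cEnd(E)
\]
of rank $\ell^2k\delta$.

\begin{lemma}\label{lem:degree}
We have $\deg\cE'=-\frac12\ell^2\,(Z'\cdot Z'')$.
\end{lemma}
\begin{proof}
On $C\times C$ we have
\[
 Z'\cdot Z=k\delta(2-2h),\qquad K_{C\times C}\cdot Z'=2\delta\big(k(2h-2)+b\big).
\]
Adjunction gives $\chi(\cO_{Z'})=\frac12Z'\cdot Z''-k\delta(h-1)-\delta b$. The contributions of $V$ and $V^\vee$ to $\deg\cM|_{Z'}$ cancel, so $\deg\cM(-Z'')|_{Z'}=\ell^2(\delta b-Z'\cdot Z'')$. Therefore
\[
 \chi(\cE')=-\tfrac12\ell^2\,(Z'\cdot Z'')+\ell^2k\delta(1-h),
\]
and the claim follows from Riemann--Roch on $Y$.
\end{proof}

\begin{lemma}\label{lem:intersection}
We have $Z'\cdot Z''\geq\beta(f)$.
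\end{lemma}
\begin{proof}
Let $\widetilde C\to Y$ be the Galois closure of $f$, with group $G$, and write $C=\widetilde C/H$. The pullback of $Z$ to $\widetilde C\times\widetilde C$ is the sum of the graphs $\Delta_\sigma$ of the elements $\sigma\in G$. The pullback of $Z'$ is $\sum_{\sigma\in T}\Delta_\sigma$ for a nonempty proper subset $T\subset G$ with $HTH=T$. For $\gamma\neq1$, let $\iota(\gamma)=\Delta_\gamma\cdot\Delta_1\geq0$. Since $\Delta_{\gamma\sigma}\cdot\Delta_\sigma=\iota(\gamma)$, we get
\[
 |H|^2\,(Z'\cdot Z'')=\sum_{\gamma\neq1}\iota(\gamma)\,|\gamma T\setminus T|.
\]
Let $H'=\{\gamma\in G:\gamma T=T\}$. This is a proper subgroup of $G$ containing $H$, so $C'=\widetilde C/H'$ is one of the curves in Definition \ref{def:kappa}. If $\gamma\notin H'$, then $\gamma T\setminus T$ is nonempty and stable under right multiplication by $H$, so it has at least $|H|$ elements.

By Hilbert's formula for the different \cite[Chapter IV, Proposition 4]{Ser79}, the sum of $\iota(\gamma)$ over the nontrivial elements of a subgroup is the ramification degree of the quotient map by that subgroup. Hence
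\[
 |H|\,(Z'\cdot Z'')\geq\sum_{\gamma\notin H'}\iota(\gamma)=b(\widetilde C/Y)-b(\widetilde C/C')=|H'|\,b(C'/Y).
\]
Since $|H'|/|H|=\deg(C/C')$, this proves the lemma.
\end{proof}

\subsection{Regluing}\label{subsec:reglue}
Let $Y^\circ\subset Y$ be the complement of finitely many points, none of them a branch point. At each of these points choose a local coordinate, always denoted $z$. It is also a local coordinate at each point $x$ of the fiber. We fix trivializations of the $\widehat V_x$, so that endomorphisms of $V|_x$ act on $\widehat V_x$ as constant matrices.

Let $(R,\fm)$ be a local Artinian $\Bbbk$-algebra with residue field $\Bbbk$. For each $x\notin f^{-1}(Y^\circ)$, choose $\gamma_x\in\mathrm{GL}_\ell(R((z)))$ congruent to $1$ modulo $\fm$. These data define a deformation $V_R$ of $V$ over $R$. It equals $V\otimes R$ over $f^{-1}(Y^\circ)$, and its completed stalk at $x$ is $\gamma_x(\widehat V_x\otimes R)$. An endomorphism of $f_*V_R$ is thus an endomorphism of $E\otimes R$ over $Y^\circ$ whose expansion at each $y\notin Y^\circ$ has the form
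\begin{equation}\label{eq:conjugate}
 \Gamma\psi\Gamma^{-1},\qquad\text{where}\quad\Gamma=\bigoplus_{f(x)=y}\gamma_x\quad\text{and}\quad\psi\in\End(\widehat E_y)\otimes R.
\end{equation}
The same holds for $\omega_Y$-valued endomorphisms, after trivializing $\omega_Y$ by $dz$.

For $\xi\in\End(V|_x)$, let $[x,\xi]\in H^1(C,\cEnd(V))$ be the class of the first-order deformation given by $\gamma_x=1+\tau\xi z^{-1}$, where $\tau^2=0$.

\begin{lemma}\label{lem:span}
Let $U\subset C$ be a dense open set lying over the complement of the branch locus. The classes $[x,\xi]$, with $x\in U$ and $\xi$ an idempotent of rank one, span $H^1(C,\cEnd(V))$.
\end{lemma}
\begin{proof}
Up to sign, the Serre duality pairing of $[x,\xi]$ with $\alpha\in H^0(\cEnd(V)\otimes\omega_C)$ is $\tr(\xi\,\alpha(x))/dz$. Idempotents of rank one span $\End(V|_x)$. So a section $\alpha$ orthogonal to all these classes vanishes on $U$, and is zero.
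\end{proof}

\section{The codimension of the critical locus}\label{sec:main}

We now prove Theorem \ref{thm:main}. Fix an irreducible component of $\Crit_\ell(f)$, with its reduced structure, and let $c\geq0$ be its codimension. Let $\cX$ be a nonempty smooth open substack of this component.

\subsection{Choice of a base point and a transversal}
Choose a smooth morphism $S\to\cX$ from an irreducible smooth affine variety, and let $V_S$ be the corresponding family of bundles. By Lemma \ref{lem:crit} and generic base change, $\cN_{V_S}$ has a nonzero section $\phi_S$ on $Y\times S$. Let $Z''$ be the union of those components $Z_0$ of $Z$ such that $\phi_S$ vanishes on $Z_0\times S$, and let $Z'$ be the union of the others. Then $Z''$ contains the diagonal, and $Z'$ is nonempty. Since $Z''\times S$ is reduced, $\phi_S$ vanishes on it scheme-theoretically.

Choose a closed point $o\in S$ at which $\phi_S$ is nonzero on every component of $Z'$. Let $V$ and $\phi$ be the restrictions of $V_S$ and $\phi_S$ to $o$. In the notation of Section \ref{subsec:support}, we have $\phi\in H^0(\cE'\otimes\omega_Y)$. Fix a point $y\in Y$, not a branch point, such that
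\begin{equation}\label{eq:nonzero}
 \phi_{pq}(y)\neq0\quad\text{for all $(p,q)\in Z'$ lying over $y$.}
\end{equation}

The first-order deformations of $V$ inside $\cX$ form a subspace $T_\cX\subset H^1(C,\cEnd(V))$ of codimension $c$. Applying Lemma \ref{lem:span} repeatedly, we choose points $x_1,\dots,x_c\in C$ and idempotents $\xi_a\in\End(V|_{x_a})$ of rank one such that
\begin{itemize}
\item the points $y_a=f(x_a)$ are distinct from each other, from $y$, and from the branch points;
\item the classes $[x_a,\xi_a]$ form a basis of $H^1(C,\cEnd(V))/T_\cX$.
\end{itemize}
Let $\varepsilon_a\in\End(\widehat E_{y_a})$ be the rank one idempotent with $\xi_a$ in the block $(x_a,x_a)$ and zero in all other blocks. Let $\Lambda_a\subset\End(\widehat E_{y_a})$ be the completed stalk of $\cE'\otimes\omega_Y$ at $y_a$. It consists of the matrices whose nonzero blocks are indexed by points of $Z'$, so it is stable under left and right multiplication by $\varepsilon_a$. Since the diagonal lies in $Z''$,
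\begin{equation}\label{eq:diagonal}
 \varepsilon_a\Lambda_a\varepsilon_a=0.
\end{equation}

\begin{definition}\label{def:G}
Let $\cG\supset\cE'\otimes\omega_Y$ be the vector bundle that agrees with $\cE'\otimes\omega_Y$ away from $y_1,\dots,y_c$, and whose completed stalk at $y_a$ is
\[
 \Lambda_a+z^{-1}\varepsilon_a\Lambda_a+z^{-2}\Lambda_a\varepsilon_a+z^{-3}\,\Bbbk[[z]]\,\phi\varepsilon_a.
\]
\end{definition}

Each block row and each block column contains $\delta$ positions indexed by $Z'$. So $\varepsilon_a\Lambda_a$ and $\Lambda_a\varepsilon_a$ both have rank $\ell\delta$, and the last three terms add lengths at most $\ell\delta$, $2\ell\delta$ and $1$. Since $\delta\leq k-1$,
\begin{equation}\label{eq:length}
 \deg\cG-\deg(\cE'\otimes\omega_Y)\leq(3\ell\delta+1)c\leq3k\ell c.
\end{equation}

\subsection{Sections with prescribed leading term}
The key point is that this one bundle $\cG$ has sections with every possible leading term at $y$, in every pole order starting from three.

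\begin{proposition}\label{prop:leading}
For every $n\geq3$, the evaluation map $H^0(Y,\cG(ny))\to\cG(ny)|_y$ is surjective.
\end{proposition}
\begin{proof}
The target is $z^{-n}\bigoplus\Hom(V|_q,V|_p)$, where the sum is over the points $(p,q)\in Z'$ above $y$. Fix one such point; note that $p\neq q$. Fix also $\xi\in\End(V|_p)$ and an idempotent $\eta\in\End(V|_q)$. We will construct a section of $\cG(ny)$ whose coefficient of $z^{-n}$ at $y$ is $\xi\,\phi_{pq}(y)\,\eta$ in the block $(p,q)$ and zero in all other blocks. This suffices: by \eqref{eq:nonzero}, these products span $\Hom(V|_q,V|_p)$ as $\xi$ and $\eta$ vary.

\emph{Construction of the section.} Let $Y^\circ=Y\setminus\{y,y_1,\dots,y_c\}$. Reglue $V$ as in Section \ref{subsec:reglue} by
\[
 \gamma_p=1+s\xi z^{2-n},\qquad\gamma_q=1+t\eta z^{-1},\qquad\gamma_{x_a}=1+\tau_a\xi_az^{-1}\quad(1\leq a\leq c),
\]
with $\gamma_x=1$ at all other points. This gives a formal deformation of $V$ over $\Bbbk[[s,t,\tau_1,\dots,\tau_c]]$. Since $\cX$ is smooth of codimension $c$, its preimage is defined by $c$ power series. Their linear parts are the coordinates of the Kodaira--Spencer map modulo $T_\cX$. By the choice of the classes $[x_a,\xi_a]$, their Jacobian with respect to $\tau_1,\dots,\tau_c$ is invertible. The formal implicit function theorem gives power series $\tau_a(s,t)$ without constant term on which these equations vanish.

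Substitute these series, and reduce to
\[
 R=\Bbbk[s,t]/(s^2,t^3),\qquad\fm=(s,t),\qquad\fm^4=0.
\]
We obtain a deformation $V_R$ of $V$ that is an $R$-point of $\cX$. Because $S\to\cX$ is smooth, it lifts to an $R$-point of $S$ centered at $o$. Pulling back $\phi_S$ gives a section $\phi_R$ of $\cEnd(f_*V_R)\otimes\omega_Y$ that reduces to $\phi$ and vanishes on $Z''\times\Spec R$. Over $Y^\circ$ the deformation is trivialized, so $\phi_R$ lies in $H^0(Y^\circ,\cE'\otimes\omega_Y)\otimes R$. Let
\[
 \Phi\in H^0(Y^\circ,\cE'\otimes\omega_Y)
\]
be its coefficient of $st^2$. We compute the poles of $\Phi$ from \eqref{eq:conjugate}. In that formula $\psi\equiv\phi$ modulo $\fm$, and the blocks of $\psi$ indexed by $Z''$ vanish because $\Gamma$ is block diagonal.

\emph{The pole at $y_a$.} Write $\varepsilon=\varepsilon_a$ and $\tau=\tau_a\in\fm$. Then
\[
 \Gamma=1+\tau z^{-1}\varepsilon,\qquad\Gamma^{-1}=1+(-\tau z^{-1}+\tau^2z^{-2}-\tau^3z^{-3})\varepsilon.
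\]
We have $\psi\in\Lambda_a\otimes R$, so $\varepsilon\psi\varepsilon=0$ by \eqref{eq:diagonal}. Also $\tau^3\psi=\tau^3\phi$, because $\fm^4=0$. Therefore
\[
 \Gamma\psi\Gamma^{-1}=\psi+\tau z^{-1}\varepsilon\psi+(-\tau z^{-1}+\tau^2z^{-2})\psi\varepsilon-\tau^3z^{-3}\phi\varepsilon.
\]
This lies in $\widehat\cG_{y_a}\otimes R$. So $\Phi$ is regular at $y_a$ as a section of $\cG$.

\emph{The pole at $y$.} The block $(x,x')$ of $\phi_R$ is $\gamma_x\psi_{xx'}\gamma_{x'}^{-1}$, which is zero when $x=x'$. We have
\[
 \gamma_p^{-1}=1-s\xi z^{2-n},\qquad\gamma_q^{-1}=1-t\eta z^{-1}+t^2\eta z^{-2}.
\]
A block whose indices include at most one of $p$ and $q$ has a pole of order at most $\max(n-2,2)<n$. The block $(q,p)$ has a pole of order at most $n-1$. The block $(p,q)$ is
\[
 (1+s\xi z^{2-n})\,\psi_{pq}\,(1-t\eta z^{-1}+t^2\eta z^{-2}).
\]
It has a pole of order at most $n$, and since $st^2\fm=0$, its coefficient of $z^{-n}$ is $st^2\,\xi\,\phi_{pq}(y)\,\eta$. Hence $\Phi$ is a section of $\cG(ny)$ with the required leading term.
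\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:leading}, the map $H^1(\cG((n-1)y))\to H^1(\cG(ny))$ is an isomorphism for every $n\geq3$. These groups vanish for large $n$, so $H^1(\cG(2y))=0$. Since $\phi$ is a nonzero section of $\cG$, it follows that $\chi(\cG(2y))>0$.

The bundle $\cG$ has rank $\ell^2k\delta\leq\ell^2k(k-1)$. Riemann--Roch, \eqref{eq:length}, and Lemmas \ref{lem:degree} and \ref{lem:intersection} give
\begin{align*}
 0<\chi(\cG(2y))&\leq\deg\cE'+\ell^2k\delta(h+1)+3k\ell c\\
 &\leq-\tfrac12\ell^2\beta(f)+\ell^2(h+1)k(k-1)+3k\ell c\\
 &=3k\ell\,\big(c-\ell\kappa(f)\big).
\end{align*}
Thus $c>\ell\kappa(f)$.
\end{proof}

\section{Splitting loci}\label{sec:splitting}

In this section $Y=\bP^1$, and the characteristic is zero or greater than $k$. We use the following results from \cite[Theorem 1.2 and Corollary 1.3]{LLV25} and \cite[Theorem 1.2]{Lar21}.
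\begin{enumerate}
\item[(a)] The stack $\Splitt$ is normal and Cohen--Macaulay.
\item[(b)] If $\vec e$ has rank $k$ and $u(\vec e)<g$, then for a general cover of degree $k$ and genus $g$, the locus $\We\subset\Pic(C)$ is nonempty and irreducible of dimension $g-u(\vec e)$.
\end{enumerate}
In these characteristics the Hurwitz space of all covers of degree $k$ and genus $g$ is irreducible \cite{Ful69}. Recall also that $\cO(\vec e\,')$ lies in $\Splitt$ if and only if it has the same degree as $\cO(\vec e)$ and $e'_1+\dots+e'_j\leq e_1+\dots+e_j$ for all $j$.

\subsection{Proof of Theorem \ref{thm:hbn}}
Write $u=u(\vec e)$. Since $\beta(f)\leq2g+2k-2$, our hypothesis gives
\begin{equation}\label{eq:range}
 u+1\leq\ell\kappa(f)\leq\ell(g-1)/6.
\end{equation}
In particular $g\geq2$. By Theorem \ref{thm:main}, $\Crit_\ell(f)$ has codimension at least $u+2$.

\begin{lemma}\label{lem:local}
The locus $\We$ is normal and Cohen--Macaulay. Each of its components has codimension $u$ and meets the preimage of $\SplittOpen$.
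\end{lemma}
\begin{proof}
In smooth charts, $f_*$ is a morphism $X\to M$ of smooth varieties, and $\Splitt$ is a Cohen--Macaulay subvariety $\Sigma\subset M$ of codimension $u$. The scheme $X\times_M\Sigma$ is locally cut out in $X\times\Sigma$ by $\dim M$ equations. So each component of $\We$ has codimension at most $u$, and none is contained in $\Crit_\ell(f)$. Thus $f_*$ is smooth at the generic point of each component, which therefore has codimension exactly $u$ and maps into $\SplittOpen$.

It follows that the equations form a regular sequence, so $\We$ is Cohen--Macaulay. By (a), it is normal outside $\Crit_\ell(f)$, which meets it in codimension at least two. Serre's criterion shows that it is normal everywhere.
\end{proof}

\begin{lemma}\label{lem:connected}
The locus $\We$ is nonempty and connected.
\end{lemma}
\begin{proof}
Suppose first that $\ell=1$, so that $u<g$. Choose a family of covers over $\Bbbk[[t]]$ whose special fiber is $f$ and whose geometric generic fiber satisfies (b). Let $\mathcal W$ be the preimage of $\Splitt$ in the relative Picard scheme of the appropriate degree. As in Lemma \ref{lem:local}, every component of $\mathcal W$ has codimension at most $u$. By that lemma, every component of its special fiber has codimension $u+1$ in the relative Picard scheme. So $\mathcal W$ is the closure of its generic fiber, and is irreducible. It is proper over a complete discrete valuation ring, so its special fiber is nonempty and connected.

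Now let $\ell\geq2$, and let $d$ be the degree of the bundles in question. Fix $x\in C$, and let $P_N$ be the irreducible family of bundles
\[
 \cO(-Nx)^{\oplus(\ell-1)}\oplus L,\qquad L\in\Pic^{d+(\ell-1)N}(C).
\]
The differences between the entries of the splitting type of a line bundle on $C$ are bounded, because twisting by $f^*\cO(1)$ reduces us to finitely many components of $\Pic(C)$. So the splitting type of a member of $P_N$ has $k(\ell-1)$ entries equal to $-N/k+O(1)$ and $k$ entries equal to $(\ell-1)N/k+O(1)$. All its proper partial sums tend uniformly to $-\infty$ as $N\to\infty$. Hence $P_N\subset\We$ for large $N$, and $\We$ is nonempty.

Let $V$ be any bundle in $\We$. For large $N$, the bundle $V(Nx)$ is globally generated, so $V$ has a subbundle $\cO(-Nx)^{\oplus(\ell-1)}$. Scaling the extension class to zero specializes $V$ to a member of $P_N$. Thus the closures of any two $\Bbbk$-points of $\We$ meet the same connected subset $P_N$ once $N$ is large.
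\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hbn}]
By Lemmas \ref{lem:local} and \ref{lem:connected}, $\We$ is normal and connected, hence irreducible. Only stability for $\ell\geq2$ remains. The stack of extensions $0\to V_1\to V\to V_2\to0$ with fixed ranks $\ell_1,\ell_2$ and fixed degrees has dimension $\dim\Bun_\ell(C)+\chi(V_1^\vee\otimes V_2)$. If the slope of $V_1$ is at least that of $V_2$, then $\chi(V_1^\vee\otimes V_2)\leq-\ell_1\ell_2(g-1)$. So the bundles that are not stable have codimension at least $(\ell-1)(g-1)$, which exceeds $u$ by \eqref{eq:range}.
\end{proof}

\subsection{Examples}
We end with three examples in characteristic zero, all with $\ell=1$, which show the limits of what can hold for every cover. The first explains why $\beta(f)$ has to take intermediate curves into account.

\begin{example}
Let $C$ be hyperelliptic of genus $g\geq3$, and let $f$ be the composite of the hyperelliptic map with a double cover $\bP^1\to\bP^1$. Then $W^1_{g-1}(C)$ has codimension $3$, however large $g$ is. The formula of Corollary \ref{cor:bn} with $k=4$ and $i=j=2$ would give $4$.
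\end{example}

In the next two examples, $C\subset\bP^1\times\bP^1$ is a general smooth curve whose projections have degrees $k$ and $m$, where $k\geq4$ and $m\geq2$. Its genus is $g=(k-1)(m-1)$. The first projection $f$ is simply branched, hence primitive. Let $H$ and $A$ be the pullbacks of $\cO(1)$ under the two projections, of degrees $k$ and $m$.

\begin{example}\label{ex:sharp}
Let $D$ be an effective divisor of degree $g-2m+1\geq0$, and let $L=A(D)$. These line bundles form a locus of codimension $2m-1$ in $\Pic(C)$, and $\chi(L)=2-m$. The two sections of $A$ defining the second projection are linearly independent over the function field of the target of $f$. So they give an injection $\cO^{\oplus2}\hookrightarrow f_*L$.

Let $\vec e=(\Bal,0,0)$, where $\Bal$ is the balanced splitting type of rank $k-2$ and Euler characteristic $-m$. Its entries are negative, and $u(\vec e)=2m$. A bundle of the same rank and degree as $\cO(\vec e)$ that contains $\cO^{\oplus2}$ lies in $\Splitt$ \cite[Lemma 1]{Lin25}. Thus $L\in\We$, and $\We$ has a component of codimension at most $2m-1<u(\vec e)$. This component must lie in the critical locus. So
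\[
 \operatorname{codim}\Crit_1(f)\leq\frac{2g}{k-1}+1,
\]
and the conclusion of Theorem \ref{thm:hbn} fails for a type with $u(\vec e)=\frac{2g}{k-1}+2$.
\end{example}

Lin proved that on a general $k$-gonal curve the components of $W^r_d(C)$ have rational singularities \cite[Corollary 1]{Lin25}. This does not extend to every cover, even in fixed codimension and arbitrarily large genus.

\begin{example}\label{ex:irrational}
Fix $a\geq22$. Let $k=2a$, and let $m$ be even and large, so that $\kappa(f)$ is large. Consider the determinantal scheme $W=W^{a-1}_{g-1}(C)$, all of whose components have codimension at most $a^2$. By \cite[Lemma 2.2]{Lar21}, the relevant maximal splitting types are indexed by certain integers $t\geq0$, and have $u=(a-t)^2+2at=a^2+t^2$. The case $t=0$ is the tame type $\vec e$ with $\cO(\vec e)=\cO(-2)^{\oplus a}\oplus\cO^{\oplus a}$. By Corollary \ref{cor:bn}, $W$ is supported on $\We$ and has codimension $a^2$, so it is Cohen--Macaulay. It is generically reduced, since at a general point its equations are pulled back along a smooth map from coordinates on the versal deformation space $\Ext^1(\cO^{\oplus a},\cO(-2)^{\oplus a})$. Hence $W=\We$, and it is normal.

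The theta characteristic $L=H^{m/2-1}\otimes A^{k/2-1}$ has $n=h^0(L)\geq km/4>g/4$. Near $L$, the scheme $W$ is the locus where an $n\times n$ matrix vanishing at $L$ has corank at least $a$. So it is cut out by a regular sequence in the product of $\Pic(C)$ with the generic determinantal cone. Its multiplicity at $L$ is therefore at least the degree of that cone, which by \cite[Chapter II]{ACGH} is
\[
 \prod_{i=0}^{a-1}\frac{(n+i)!\,i!}{(n-a+i)!\,(a+i)!}\geq\Big(\frac{n-a}{2a}\Big)^{a^2}\geq\Big(\frac{g-4a}{8a}\Big)^{a^2}.
\]
On the other hand, a rational singularity of dimension $d$ and embedding dimension $v$ has multiplicity at most $\binom{v-1}{d-1}$ \cite{HW15}. Here $d=g-a^2$ and $v\leq g$, so this bound is at most
\[
 \binom{g-1}{a^2}\leq\Big(\frac{\mathrm{e}\,g}{a^2}\Big)^{a^2}.
\]
Since $a>8\mathrm{e}$, the two estimates are incompatible for large $g$. So $W$ does not have a rational singularity at $L$.
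\end{example}

\end{document}
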